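\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thx}{Theorem}
\renewcommand{\thethx}{\Alph{thx}}
\theoremstyle{definition}
\newtheorem{qua}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}
\parskip1ex

\title[Optimal pinching of plane bundles]{Beyond almost Fuchsian space in dimension four: the optimal pinching of a plane bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the plane bundle of Euler number $e$ over a closed oriented surface of Euler characteristic $\chi<0$. We prove that for $0<\delta\le 2/5$ the manifold $E$ carries a convex cocompact metric with sectional curvatures in $[-1,-\delta]$ if and only if $3\delta|e|\le 2(1-\delta)|\chi|$. This determines the optimal pinching constant of every bundle with $|e|\ge|\chi|$. It also shows that the criterion $|e|\le|\chi|$, proposed by Gromov, Lawson and Thurston for hyperbolic metrics, is the exact criterion for $2/5$-pinched ones. The extremal metrics are explicit. The obstruction comes from a count of minimal surfaces graded by normal Euler number, which we compute for every negatively curved convex metric on a handlebody.
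\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivating Questions}
A negatively curved manifold with the homotopy type of a closed surface can often be read off from a minimal surface inside it. Uhlenbeck \cite{Uhl83} showed this for almost Fuchsian three-manifolds, where the minimal surface has principal curvatures less than one and the manifold is its normal bundle. Huang and Lowe \cite{HL21} asked how badly such a manifold can behave. They bounded the volume of its convex core and the dimension of its limit set in terms of the genus, also when the principal curvatures reach one; see \cite{NSS25} for more on this borderline case.

In dimension four the same question concerns a more basic invariant, because the normal bundle can twist. Bronstein \cite{Bro23} constructed almost Fuchsian structures on nontrivial plane bundles. For an almost Fuchsian manifold the Euler number is controlled by the Gauss and Ricci equations. Beyond that class a minimal surface may have double points, each of which changes the Euler number of its normal bundle by two. The equations then say nothing about the ambient bundle.

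Gromov, Lawson and Thurston \cite{GLT88} found the first hyperbolic metrics on nontrivial plane bundles, and proposed $|e|\le|\chi|$ as the criterion for their existence. Further examples are due to Kuiper \cite{Kui88}, Luo \cite{Luo92}, and Anan'in and Chiovetto \cite{AC16}, who reach $|e|/|\chi|=3/5$. Kapovich proved a doubly exponential upper bound for $|e|$ (see \cite{Kap07,AC16}). On the other hand, Anderson \cite{And87} showed that every plane bundle carries a complete metric of pinched negative curvature, with a pinching constant depending on the bundle. This leads to two questions.

\begin{qua}\label{q1}
Given $\delta>0$, which plane bundles carry a metric with sectional curvatures in $[-1,-\delta]$?
\end{qua}

\begin{qua}\label{q2}
Is there a pinching constant for which $|e|\le|\chi|$ is the exact criterion?
\end{qua}

For convex cocompact metrics we answer Question \ref{q1} for all $\delta\le 2/5$, and we answer Question \ref{q2}.

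\subsection{Notation and Terminology}
Throughout, $S$ is a closed oriented surface with $\chi=\chi(S)<0$.
\begin{enumerate}
\item $E_e$ is the total space of the oriented plane bundle over $S$ with Euler number $e$.
\item A metric is \emph{$\delta$-pinched} if its sectional curvatures lie in $[-1,-\delta]$. It is \emph{convex cocompact} if it is complete and has a nonempty compact totally convex subset.
\item A \emph{convex manifold} is a connected, oriented, complete Riemannian four-manifold with strictly convex boundary, with curvature bounded above by a negative constant, and with a positive lower bound on the length of noncontractible loops. It need not be compact. In families these bounds are uniform.
\item $R$ is a compact oriented surface with $\chi(R)<0$, presented as a disc with $r$ bands whose cocores are $\alpha_1,\dots,\alpha_r$. A \emph{ribbon} in a convex manifold $X$ is an embedding $\iota:R\to\partial X$ that induces an isomorphism $\pi_1R\to\pi_1X$. Its boundary curve $\gamma=\iota|_{\partial R}$ is framed in $\partial X$ by the direction tangent to the ribbon.
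\item A \emph{dual sphere} for the $j$-th band is an embedded two-sphere in $\partial X$ that meets the ribbon transversally, exactly in $\alpha_j$.
\item Let $u:R\to X$ be an immersion with boundary $\gamma$, transverse to $\partial X$. The framing projects to a nowhere zero section of the normal bundle of $u$ over $\partial R$. We write $n(u)$ for the Euler number of the normal bundle relative to this section.
\end{enumerate}

\subsection{Main results}

\begin{thx}\label{A}
Let $0<\delta\le 2/5$. Then $E_e$ carries a convex cocompact $\delta$-pinched metric if and only if
\begin{equation}\label{main}
|e|\le\frac{2(1-\delta)}{3\delta}\,|\chi| .
\end{equation}
If $\delta>2/5$ and $E_e$ carries such a metric, then $|e|<|\chi|$.
\end{thx}

\begin{cor}
If $|e|\ge|\chi|$, the best pinching constant of a convex cocompact metric on $E_e$ is
\[
\delta_e=\frac{2|\chi|}{2|\chi|+3|e|},
\]
and it is attained. For the tangent bundle of $S$ it equals $2/5$.
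\end{cor}

\begin{cor}
$E_e$ carries a convex cocompact $2/5$-pinched metric if and only if $|e|\le|\chi|$. It carries a convex cocompact $1/4$-pinched metric if and only if $|e|\le2|\chi|$.
\end{cor}

Both corollaries are immediate from Theorem \ref{A}. The case $\delta=1$ of that theorem contains the inequality predicted in \cite{GLT88}, for convex cocompact hyperbolic metrics. The existence half of Theorem \ref{A} follows from an explicit construction.

\begin{thx}\label{B}
Let $g_0$ be a hyperbolic metric on $S$, and let $\eta$ be a connection form of constant curvature on the unit circle bundle of $E_e$. For every $e$, and with $\delta=\delta_e$, the metric
\begin{equation}\label{metric}
dr^2+\frac{\sinh^2(\sqrt\delta\,r)}{\delta}\,\eta^2+\frac{\cosh^2r}{\delta}\,g_0
\end{equation}
on $E_e$ is convex cocompact and $\delta$-pinched.
\end{thx}

The obstruction rests on the following existence theorem. It produces minimal surfaces whose normal bundle twists exactly as much as that of an embedded surface. No pinching is assumed.

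\begin{thx}\label{C}
Let $\iota$ be a ribbon in a compact convex manifold $X$, and suppose that every band has a dual sphere. Then there are arbitrarily $C^\infty$-small perturbations of $\gamma$ in $\partial X$ that bound an immersed minimal surface $u$, homotopic to $\iota$, with $n(u)=0$.
\end{thx}

Several ingredients are borrowed. Metrics of the shape \eqref{metric} appear in \cite{And87}. The twistor inequality for minimal surfaces, and the role of the constant $2/5$ in it, are in the work of Fine and Panov \cite{FP09}. Degree theory for minimal surfaces goes back to Tomi and Tromba \cite{TT78} and White \cite{Whi87}, and the codimension count for branch points to B\"ohme and Tromba \cite{BT81}. The closest precedent for Theorem \ref{C} is due to Fine \cite{Fin21}. He grades the count of minimal discs in $\mathbb H^4$ by self-linking number, and deduces that an unknot at infinity bounds a minimal disc of self-linking number zero.

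We know no way to deform an arbitrary convex metric on a handlebody to a standard one, so isotopy invariance of the count is not enough here. Instead we twist one band of the ribbon many times. This does not change its isotopy class, but it forces every minimal surface with $n=0$ to have a narrow neck along that band. The manifold can then be cut open and reglued at the neck without changing the count.

\begin{rem}
Our proof of the obstruction uses convex cocompactness, and does not cover general complete metrics. For $\delta>2/5$, Theorems \ref{A} and \ref{B} give a necessary condition and a sufficient condition that do not match.
\end{rem}

\subsection{Outline of the paper}
Section 2 collects preliminaries, and Theorem \ref{B} is proved in \S3. In \S4 we define the count of minimal surfaces. We compute it in \S5, which proves Theorem \ref{C}. In \S6 we apply Theorem \ref{C} to long subsurfaces of a cyclic cover of $S$ and obtain Theorem \ref{A}.

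\section{Preliminaries}

\subsection{Minimal surfaces in four-manifolds}
Let $u$ be a minimal immersion of an oriented surface into an oriented four-manifold. Write $T$ and $\nu$ for its tangent and normal bundles, $K$ and $K^\perp$ for their curvatures, and $A$ for the second fundamental form. The Gauss and Ricci equations read
\begin{equation}\label{GR}
K=\sec(T)-\tfrac12|A|^2,\qquad K^\perp=\Rm_{1234}+q,\qquad |q|\le\tfrac12|A|^2 .
\end{equation}
Here $\Rm_{1234}$ is the mixed component of the ambient curvature in an adapted orthonormal frame. For a $\delta$-pinched metric, Berger's inequality \cite{Ber60} states that
\begin{equation}\label{berger}
|\Rm_{1234}|\le\tfrac23(1-\delta).
\end{equation}
If the surface is $R$ and its boundary curve has curvature vector $\kappa$, the Gauss--Bonnet formula gives
\begin{equation}\label{GB}
\int_R\Big(-\sec(T)+\tfrac12|A|^2\Big)\le 2\pi|\chi(R)|+\int_{\partial R}|\kappa| .
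\end{equation}

\subsection{Convex manifolds}\label{convex}
A convex function composed with a harmonic map is subharmonic. Hence a harmonic map of a compact surface whose boundary lies in a totally convex set lies in that set. We call this the maximum principle.

Near the boundary of a convex manifold $X$, minus the distance to $\partial X$ is convex. Let $u$ be a nonconstant conformal harmonic map to $X$ with boundary in $\partial X$. By the strong maximum principle $u$ sends the interior to the interior, and by the Hopf lemma it is transverse to $\partial X$. In particular it has no boundary branch points.

The next lemma makes the boundary look hyperbolic wherever we wish.

\begin{lem}\label{collar}
Let $X$ be a compact convex manifold, $x$ the distance to $Y=\partial X$, and $h$ any metric on $Y$. Let $x_0>0$ be small. After scaling the metric and changing it on $\{x<x_0\}$, the interior of $X$ becomes a complete manifold $X^+$ such that:
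\begin{enumerate}
\item the curvature is bounded above by a negative constant;
\item the metric is $(dx^2+h)/x^2$ for small $x$;
\item $\{x\ge t\}$ is a convex manifold for $0<t\le x_0$.
\end{enumerate}
The construction works for compact families of metrics $h$. It also works on a covering space of $X$, if $h$ agrees with a lifted metric outside a compact set.
\end{lem}

\begin{proof}
In the collar the metric is $dx^2+g_x$ and $-x$ is convex. Let $\varphi(x)$ be convex and nonincreasing, equal to $0$ for $x\ge x_0/2$ and to $-\log x+\mathrm{const}$ near $0$. Then $\varphi$ is a convex function on $X$. If we multiply the metric by $e^{2\varphi}$, the new curvature of the plane spanned by orthonormal $e_1,e_2$ is $e^{-2\varphi}$ times
\[
\sec(e_1,e_2)-\sum_{i=1,2}\nabla^2\varphi(e_i,e_i)+\sum_{i=1,2}(e_i\varphi)^2-|\nabla\varphi|^2\le\sec(e_1,e_2).
\]
The level sets of $x$ stay strictly convex, since $\varphi$ is nondecreasing in the outward direction. After scaling, the metric is $(dx^2+g_x)/x^2$ near $x=0$.

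Now replace $g_x$ by $(1-\beta)g_x+\beta h$. Here $\beta(x)$ equals $1$ near $0$ and vanishes for $x\ge x_1$, and $x_1$, $|x\beta'|$ and $|x^2\beta''|$ are small. On unit balls in $\{x\le x_1\}$ the result is $C^2$-close to the upper half-space metric. So its curvature is close to $-1$, and the principal curvatures of the level sets are close to $1$. All bounds are uniform in the cases listed.
\end{proof}

Note that $X$ is joined to $\{x\ge t\}\subset X^+$ by a family of convex manifolds. We first shrink $X$ to $\{x\ge x_0\}$ in the old metric, and then enlarge it in the new one.

A \emph{defining function} is a smooth function $\tilde x$ that is positive in the interior, vanishes to first order at infinity, and equals $x$ outside a compact subset of the compactified manifold. The principal curvatures of $\{\tilde x=t\}$ tend to $1$ as $t\to0$, so $\{\tilde x\ge t\}$ is a convex manifold for small $t$. Over an open set where $h$ is flat, $X^+$ is hyperbolic near infinity.

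\section{The Extremal Metrics}

\noindent\textit{Proof of Theorem \ref{B}:}

Put $\varepsilon=1-\delta$, $f=\sinh(\sqrt\delta\,r)/\sqrt\delta$, $c=\cosh r$ and $t=\tanh r$. The choice $\delta=\delta_e$ means that $|e|/|\chi|=2\varepsilon/3\delta$. So, for a suitable orientation, $d\eta$ is $2\varepsilon/3\delta$ times the area form of $g_0$. The metric \eqref{metric} is smooth and complete, and the tubes $\{r\le r_0\}$ are strictly convex. It remains to bound the curvature, and we may assume $r>0$. Set
\[
w=\frac{\varepsilon f}{3c^2},\qquad v=f'-ft,\qquad m=\frac{\varepsilon v}{3c^2}.
\]
Take the orthonormal coframe $e^0=dr$, $e^1=f\eta$, with $e^2,e^3$ horizontal. The connection forms are
\begin{gather*}
\omega^1_0=\frac{f'}{f}e^1,\qquad \omega^2_0=te^2,\qquad \omega^3_0=te^3,\\
\omega^1_2=we^3,\qquad \omega^1_3=-we^2,\qquad \omega^2_3=\bar\omega-we^1,
\end{gather*}
where $\bar\omega$ is the connection form of $g_0$. The curvature forms are
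\begin{align*}
\Omega^0_1&=-\delta e^{01}-2me^{23}, & \Omega^0_2&=-e^{02}+me^{31}, & \Omega^0_3&=-e^{03}+me^{12},\\
\Omega^2_3&=-b_1e^{23}-2me^{01}, & \Omega^3_1&=-b_2e^{31}+me^{02}, & \Omega^1_2&=-b_2e^{12}+me^{03},
\end{align*}
with
\[
b_1=\frac{\delta}{c^2}+t^2+3w^2,\qquad b_2=\frac{tf'}{f}-w^2 .
\]
A unit decomposable bivector $\xi$ satisfies $\xi_{01}\xi_{23}=-(\xi_{02}\xi_{31}+\xi_{03}\xi_{12})$. Therefore
\[
-\sec(\xi)=\delta\xi_{01}^2+b_1\xi_{23}^2+\xi_{02}^2+\xi_{03}^2+b_2(\xi_{31}^2+\xi_{12}^2)+6m\,\xi_{01}\xi_{23}.
\]
This is at most $1$ if $b_1,b_2\le1$ and $9m^2\le\varepsilon(1-b_1)$. Rewriting the last term with the relation above, we see that it is at least $\delta$ if $b_1,b_2\ge\delta$ and $9m^2\le\varepsilon(b_2-\delta)$.

To check these conditions we first show that
\begin{equation}\label{key}
v^2\le c^2-\tfrac13\varepsilon f^2 .
\end{equation}
We have $(cv)'=-\varepsilon fc$, $cv=1$ at $r=0$, and $0\le f\le\sinh r$. Hence $-c^2/2\le cv\le1$. So $v^2\le\max(1,c^2/4)$, and \eqref{key} follows from $f^2\le c^2-1$.

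Now $b_1\ge\delta/c^2+\delta t^2=\delta$, and $b_2\le1$ because $f'/f\le\coth r$. By \eqref{key},
\[
1-b_1=\frac{\varepsilon}{c^4}\Big(c^2-\frac{\varepsilon f^2}{3}\Big)\ge\frac{\varepsilon v^2}{c^4}.
\]
Next, $(f'\sinh r-\delta fc)'=\varepsilon f'c\ge\varepsilon f'$. Integrating and dividing by $fc$ gives $tf'/f-\delta\ge\varepsilon/c\ge\varepsilon/c^2$. Using \eqref{key} again,
\[
b_2-\delta\ge\frac{\varepsilon}{c^4}\Big(c^2-\frac{\varepsilon f^2}{9}\Big)\ge\frac{\varepsilon v^2}{c^4}.
\]
Since $9m^2=\varepsilon^2v^2/c^4$, all the conditions hold. \qed

\section{Counting Minimal Surfaces}

\subsection{Solutions}
Let $\iota$ be a ribbon in a convex manifold $X$. A \emph{solution} is a complex structure $j$ on $R$ together with a smooth weakly conformal harmonic map $u:R\to X$ such that:
\begin{itemize}
\item $u|_{\partial R}$ is a reparametrization of $\gamma$;
\item $u$ is homotopic to $\iota$ by a homotopy that keeps $\partial R$ on $\gamma$.
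\end{itemize}
We identify solutions that differ by a diffeomorphism of $R$ isotopic to the identity.

Fix one band, with cocore $\alpha$. In it take a rectangle $Q=[-3,3]\times[-1,1]$ with $\alpha=\{0\}\times[-1,1]$ and long sides $I^\pm\subset\partial R$. Parametrize a solution so that $u|_{\partial R}=\gamma$. A \emph{crossing arc} is an embedded arc from $I^-$ to $I^+$ that is isotopic to $\alpha$ through such arcs. Let $d(u)$ be the infimum of the $u$-lengths of crossing arcs. Both $d$ and $n$ are continuous on the space of immersed solutions.

We will twist the band as follows. Choose coordinates $(z_1,z_2,z_3)$ on a neighborhood of $\iota(Q)$ in $\partial X$, in which the ribbon is $\{z_3=0,\ |z_2|\le1\}$. Let $b(z_1)\in[0,1]$ vanish exactly on $[-1,1]$ and equal $1$ for $|z_1|\ge2$. Let $\theta(z_1)$ equal $0$ for $z_1\le-1$ and $2\pi$ for $z_1\ge1$. For $m\in\Z$ and $0\le\lambda\le1$ put $b_\lambda=\lambda+(1-\lambda)b$. Define $\iota_{m,\lambda}$ to be $\iota$ outside $Q$, and on $Q$ to be
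\begin{equation}\label{twist}
(z_1,z_2)\longmapsto(z_1,\ b_\lambda z_2\cos m\theta,\ b_\lambda z_2\sin m\theta).
\end{equation}
For $\lambda>0$ this is a ribbon. For fixed $m$ its boundary converges smoothly, as $\lambda\to0$, to an immersed curve $\gamma_0$ that does not depend on $m$. The curve $\gamma_0$ identifies the \emph{facing points} $(z_1,\pm1)$ with $|z_1|\le1$, and no others. Solutions with boundary $\gamma_0$ are defined as above.

\subsection{Glued targets}
Let $C$ be a convex manifold, let $a_1,a_2\in\partial C$, and let $\mu>0$. Suppose that the balls of radius $20\mu$ about $a_1$ and $a_2$ are embedded, convex and disjoint, and that $\tau$ is an orientation-preserving isometry between them with $\tau a_1=a_2$. The \emph{glued target} $W$ is obtained from $C$ by identifying the closed balls of radius $10\mu$ by $\tau$. Let $a\in W$ be the image of $a_1$ and $a_2$.

The space $W$ is not a manifold. By Reshetnyak's gluing theorem its universal cover is a CAT(0) space, in which the copies of the universal cover of $C$ are convex.

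A map $u:R\to W$ is called smooth if there is a crossing arc, called a \emph{cut}, with two properties:
\begin{itemize}
\item its image lies in the open ball $B(a,8\mu)$;
\item on $R$ cut along this arc, $u$ lifts to a smooth map to $C$ that sends the two copies of the arc near $a_1$ and $a_2$ respectively, and the two sides fit together smoothly by $\tau$.
\end{itemize}
A ribbon in $W$ is a smooth embedding into the image of $\partial C$ that has $\alpha$ as a cut and induces an isomorphism on $\pi_1$. We also require the coordinate neighborhood of $Q$ to lie in $B(a,5\mu)$.

A smooth map lifts locally to $C$. So solutions, $n(u)$ and $d(u)$ are defined as before, and the maximum principle and \S\ref{convex} still apply.

For a solution, every crossing arc of length less than $2\mu$ is a cut. Indeed, its image lies in $B(a,7\mu)$. In the universal cover, the discs enclosed between this arc, a given cut and $I^\pm$ have boundary in one lift of $B(a,8\mu)$. By the maximum principle they lie in that lift, so we may change sheets on them by $\tau$.

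\subsection{Compactness}

\begin{pro}\label{compact}
Consider a convergent sequence in a smooth family of convex manifolds or of glued targets. Let $\gamma_k$ be boundaries of ribbons converging smoothly to $\gamma$, and let $u_k$ be immersed solutions with boundary $\gamma_k$. Assume that either $\gamma$ is embedded, or $\gamma=\gamma_0$ and $d(u_k)\ge\mu>0$. For glued targets assume also $d(u_k)\le\mu$.

Then a subsequence converges smoothly, after reparametrization, to a possibly branched solution. Along this subsequence, the normal Euler numbers relative to any convergent sequence of framings are bounded.
\end{pro}

\begin{proof}
By \eqref{GB} the areas are bounded. We have two further properties, uniformly in $k$.

(a) Essential loops in $R$ have $u_k$-length bounded below. This holds because $u_k$ is injective on $\pi_1$.

(b) An embedded arc with endpoints on $\partial R$ and small $u_k$-length is homotopic, relative to its endpoints, to a subarc of $\partial R$ of small length. To see this, pass to universal covers. The lift of $\gamma$ to the boundary of the universal cover of $R$ is a proper map, and it is injective if $\gamma$ is embedded. The lift of $\gamma_0$ identifies only pairs of facing points. An embedded arc whose lift has endpoints near such a pair is a crossing arc, so it has length at least $\mu$. This proves (b).

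By the length--area method, (a), (b) and the area bound exclude annuli and strips of large modulus around essential curves and arcs. So the hyperbolic metrics on the doubles of $(R,j_k)$ have systole bounded below. By Mumford's compactness theorem, the complex structures converge along a subsequence after we precompose with diffeomorphisms $f_k$ of $R$.

The energies are bounded. By the Courant--Lebesgue lemma, each point is enclosed by a circle or half circle with arbitrarily short image, whose radius is bounded below in terms of that length. By (b) the boundary arc cut off by a half circle also has short image. By the maximum principle the enclosed disc has small image. Hence the maps are equicontinuous.

In a glued target, take for each $k$ a cut of length less than $2\mu$. A disc whose image has diameter less than $\mu$ either misses the cut or maps into $B(a,8\mu)$. In both cases it lifts to $C$, so the local arguments below apply.

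In Fermi coordinates about $\gamma_k$, three components of $u_k$ vanish on the boundary. By conformality the fourth satisfies the Neumann condition. So a gradient bound implies bounds on all derivatives, by linear elliptic theory. Suppose the gradients were unbounded. Rescaling the domain at a point of maximum gradient would give maps that converge in $C^1_{\rm loc}$ to a nonconstant map, contradicting equicontinuity. Thus a subsequence converges smoothly.

The limit is conformal and harmonic, and weakly monotone on $\partial R$. By \S\ref{convex} it has no boundary branch points, so its boundary values reparametrize $\gamma$. The maps $u_k\circ f_k$ are homotopic to each other for large $k$. Hence the $f_k$ lie in one isotopy class, which we may take to be trivial. In a glued target, the chosen cut of $u_k$ is a cut for the limit when $k$ is large. So the limit is a solution.

Finally, $2\pi$ times the relative Euler number is $\int K^\perp$ plus the boundary integral of the connection form of the projected framing. The first term is bounded by \eqref{GR} and \eqref{GB}. The second converges, since the limit is immersed and transverse to the boundary along $\partial R$.
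\end{proof}

\subsection{Generic boundary curves}
Use tubular coordinates about $\gamma$ to associate to a small $p:\partial R\to\R^2$ a curve $\gamma_p$ in the boundary of the target. It bounds a nearby ribbon. Let $P$ be a separable Banach space of smooth maps $p$ that is dense in $C^\infty$.

\begin{pro}\label{generic}
Consider a smooth family, indexed by $s\in[0,1]$, of convex manifolds or glued targets with ribbons. For a residual set of small $p\in P$:
\begin{enumerate}
\item for every $s$, all solutions with boundary $\gamma_{s,p}$ are immersed;
\item the solutions with $s\in\{0,1\}$ are nondegenerate, and they form the boundary of the one-manifold of all solutions.
\end{enumerate}
\end{pro}

\begin{proof}
The argument is local near a solution, so the gluing plays no role. The tangent plane of a solution extends smoothly over its branch points \cite{GOR73}. Thus $u^*TX=T\oplus\nu$ smoothly, and the off-diagonal part of the connection is a smooth one-form $B$ with values in $\operatorname{Hom}(T,\nu)$. After multiplication by the conformal factor, the Jacobi operator $L$ on $\nu$ is a self-adjoint Laplace-type operator with smooth coefficients on all of $R$.

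Let $\mathcal J$ be its kernel in $C^{2,\alpha}$, with no boundary condition, and let $\mathcal J_0$ be its Dirichlet kernel. Restriction to $\partial R$ is a Fredholm map of index $0$ on $\mathcal J$. Its image is the annihilator of the normal derivatives of elements of $\mathcal J_0$. By transversality to the boundary, the variations $\dot p\in P$ project to a dense set of sections of $\nu|_{\partial R}$.

Near an immersed solution we write surfaces as graphs, as in \cite{Whi87}. The linearized problem is the Dirichlet problem for $L$. By unique continuation \cite{Aro57}, a nonzero element of $\mathcal J_0$ has nonzero normal derivative. So the variations $\dot p$ fill the cokernel. The immersed solutions therefore form a Banach manifold whose projection to $P$ is Fredholm of index $1$, or of index $0$ if $s$ is fixed. The Sard--Smale theorem \cite{Sma65} now shows that (2) follows from (1).

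\begin{proof}[Claim]\renewcommand{\qedsymbol}{}
For every interior point $\zeta$, the map $\mathcal J\to\operatorname{Hom}(T_\zeta R,\nu_\zeta)$, $\xi\mapsto\nabla\xi(\zeta)$, is onto.
\end{proof}

Otherwise some nonzero functional $\ell$ of $\nabla\xi(\zeta)$ vanishes on $\mathcal J$. Since it vanishes on $\mathcal J_0$, there is a distribution $w$ with $Lw=\ell$ and $w|_{\partial R}=0$. By Green's formula the normal derivative of $w$ annihilates the boundary values of $\mathcal J$. After subtracting an element of $\mathcal J_0$, we may assume that $w$ has zero Cauchy data. By unique continuation $w$ is supported at $\zeta$. Then $Lw$ is zero or has order at least two, whereas $\ell$ has order one. This proves the claim.

To prove (1), describe the branched solutions as the zeros of a smooth map $G(s,p,u,j,\zeta)$. Here $u$ is a $C^{2,\alpha}$ map with $u(\partial R)\subset\gamma_{s,p}$, $j$ lies in a local slice for Teichm\"uller space, and $\zeta$ is an interior point. The components of $G$ are:
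\begin{itemize}
\item the tension field of $u$;
\item the component along $\gamma_{s,p}$ of the normal derivative of $u$;
\item the values of the Hopf differential at $M$ fixed interior points;
\item $du(\zeta)$.
\end{itemize}
The first two components form an elliptic boundary problem, so $G$ is Fredholm in $(u,j,\zeta)$. When they vanish, the Hopf differential is holomorphic and real on the boundary. If $M$ exceeds the number of zeros of a holomorphic quadratic differential on the double, it then vanishes with the third component. The same holds for the linearized equations.

At a zero of $G$, take a vector in $\ker DG$ with $\dot s=0$. Both the tension field and the Hopf differential vanish to first order along it, hence so does the mean curvature away from the branch points. So $\xi=\dot u^\perp$ lies in $\mathcal J$, and its boundary value is the projection of $\dot p$. The last component gives $\nabla\dot u+\nabla_{\dot\zeta}du=0$ at $\zeta$. The second term takes values in $T$, because $du(\zeta)=0$. Taking normal parts,
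\[
\nabla\xi(\zeta)=-B\,\dot u^{\top}(\zeta).
\]
The right side lies in a subspace of dimension at most two of the four-dimensional space $\operatorname{Hom}(T_\zeta R,\nu_\zeta)$. By the claim, $\xi$ lies in a subspace of $\mathcal J$ of codimension at least two. Restriction to $\partial R$ has index at most $-2$ on that subspace, so $\dot p$ lies in a closed subspace of $P$ of codimension at least two. Allowing $\dot s\neq0$ adds at most one dimension. Hence $\ker DG\to P$ is never onto.

Let $\mathcal B_i$ be the set of zeros of $G$ where $DG$ has cokernel of dimension $i$. Near a point of $\mathcal B_i$, compose $G$ with a projection onto the image of $DG$ at that point. The zero set of the composite is a manifold. It contains $\mathcal B_i$ locally, its tangent space at nearby points of $\mathcal B_i$ is $\ker DG$, and its projection to $P$ is Fredholm. Countably many such manifolds cover the branched solutions. Every branched solution is a critical point of one of these projections, so (1) follows from the Sard--Smale theorem.
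\end{proof}

Let $\iota$ be a ribbon in a convex manifold $X$. By Propositions \ref{compact} and \ref{generic}, for generic small $p$ there are finitely many solutions with boundary $\gamma_p$. Define
\[
\Ncal(X,\iota)=\#\{\text{solutions with } n(u)=0\}\bmod 2 .
\]
Near a generic $p$ this number is constant, by compactness and nondegeneracy. In a family, the solutions with $n=0$ form a compact one-manifold after a further generic perturbation. Hence $\Ncal$ does not depend on $p$, and \emph{it is constant in smooth families of convex manifolds with ribbons}.

\section{Pinching a Band}

In this section we show that $\Ncal(X,\iota)=1$ under the hypotheses of Theorem \ref{C}. We begin with two facts about twisting.

\begin{lem}\label{belt}
If the band has a dual sphere, $m$ is even and $\lambda>0$, then $\iota_{m,\lambda}$ is isotopic to $\iota$.
\end{lem}

\begin{proof}
Make the band narrow and slide the twisting into a collar $S^2\times[0,1]$ of the dual sphere. The twisting is then produced by the diffeomorphism that rotates the spheres through $m$ full turns about the axis through the band. Since $\pi_1SO(3)=\Z/2$, this diffeomorphism is isotopic to the identity relative to the boundary of the collar.
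\end{proof}

\begin{lem}\label{gap}
Fix $\mu>0$ and finitely many compact families of convex manifolds and glued targets, with ribbons and coordinates near $Q$. There are an even $m$ and a $\lambda>0$ such that the following holds for all sufficiently small perturbations of the boundary of $\iota_{m,\lambda}$. An immersed solution with $n(u)=0$ has $d(u)<\mu$ if the target is a convex manifold, and $d(u)\ne\mu$ if it is a glued target.
\end{lem}

\begin{proof}
Suppose not. Take even $m_k\to\infty$, and take $\lambda_k$ and the perturbations so small that the boundary curves $\gamma_k$ converge smoothly to $\gamma_0$. We obtain solutions $u_k$ with $n(u_k)=0$ that satisfy the hypotheses of Proposition \ref{compact}.

Fix a framing of $\gamma_0$, and carry it to a convergent sequence of framings of $\gamma_k$. By \eqref{twist}, the ribbon framing makes $m_k$ turns along each of $I^+$ and $I^-$. The two contributions have the same sign, because the twisting of a framing in an oriented three-manifold does not depend on the orientation of the curve. So the Euler number of $u_k$ relative to the convergent framings is $\pm2m_k+O(1)$. This contradicts Proposition \ref{compact}.
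\end{proof}

\noindent\textit{Proof of Theorem \ref{C}:}

Choose a spine of $R$ that is a rose whose $j$-th petal crosses $\alpha_j$ once, at a point $o_j$. Up to isotopy a ribbon is determined by its germ along the spine, so we may pass to thinner ribbons freely. Near each $o_j$ choose oriented coordinates $y=(y_1,y_2,y_3)$ on $Y=\partial X$, in which the ribbon is $\{y_3=0\}$ and the spine is the $y_1$-axis. Choose a metric $h$ on $Y$ that is Euclidean in these coordinates, and form $X^+$ by Lemma \ref{collar}.

\emph{Step 1: replacing bands by small handles.} For $0\le k\le r$, let $R_k$ be $R$ cut along $\alpha_1,\dots,\alpha_k$. Let $\hat X_k$ be the cover of $X^+$ associated with $\pi_1R_k$. The surface $R_k$ embeds in the boundary at infinity of $\hat X_k$. For $j\le k$ the cut spine has two ends $o_j^-$ and $o_j^+$, near which it is $\{y_1\le0\}$ and $\{y_1\ge0\}$ respectively.

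Fix a small $\rho>0$. In the chart at $o_j^-$, let $B_j^-$ be the ball whose diameter is the segment $[0,\rho]$ of the $y_1$-axis. In the chart at $o_j^+$, let $B_j^+$ be the ball with diameter $[-\rho,0]$. For $s\in[0,1]$, let $\tau_s$ be the M\"obius map from the first chart to the second obtained by conjugating translation by $(-2s/\rho,0,0)$ with $y\mapsto y/|y|^2$. It fixes $0$ and preserves the $y_1$-axis and the plane $\{y_3=0\}$. The map $\tau_0$ is the identity in coordinates. The map $\tau_1$ is the reflection $y_1\mapsto-y_1$ followed by inversion in $\partial B_j^+$, so it takes $B_j^-$ to the exterior of $B_j^+$.

The metric is hyperbolic on a neighborhood of the half-spaces over these balls. Delete the half-spaces from $\hat X_k$, and glue the resulting totally geodesic walls by $\tau_1$, for each $j\le k$. We obtain a complete negatively curved manifold $X_k^+$. The cut spine and the germ of the ribbon close up in its boundary at infinity.

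Choose a defining function $\tilde x$ on $X_k^+$ and a small $t$, and put $X_k=\{\tilde x\ge t\}$. This is a convex manifold with a ribbon. Its count $\Ncal(X_k)$ does not depend on $\tilde x$, on $t$, on $\rho$, or on the cutoff $\beta$ in Lemma \ref{collar}, since admissible choices are joined by paths. By \S\ref{convex}, $\Ncal(X_0)=\Ncal(X,\iota)$.

For $k<r$, the $(k+1)$-st band has a dual sphere in both $X_k$ and $X_{k+1}$. In $X_k$ it is a lift of the given dual sphere, which misses the balls $B_j^\pm$ with $j\le k$ because $\rho$ is small. In $X_{k+1}$ it is $\partial B_{k+1}^\pm$.

\emph{Step 2: $\Ncal(X_k)=\Ncal(X_{k+1})$.} Write $o^\pm=o^\pm_{k+1}$. Let $Z$ be obtained from $\hat X_{k+1}$ by attaching only the first $k$ handles. We define totally convex subsets $Z_0,Z_1\subset Z$ and local isometries
\[
Z_0\to X_k^+,\qquad Z_1\to X_{k+1}^+ .
\]
The $2k$ half-spaces deleted from $\hat X_k$ pull back to a disjoint family in $\hat X_{k+1}$. Of these, $2k$ were deleted in forming $Z$. We get $Z_0$ by deleting the others, and the first map is induced by the covering. We get $Z_1$ by deleting the half-spaces over the balls concentric with $B_{k+1}^\pm$ and of half the radius. The second map is given by $\tau_1^{\pm1}$ on the two shells that remain, and by the identity elsewhere. Each $Z_i$ is complete with totally geodesic boundary. It therefore embeds, as a totally convex subset, in the cover of $X_{k+i}^+$ associated with $\pi_1Z_i$.

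Choose the defining functions of $X_k^+$ and $X_{k+1}^+$ to be $x$ near the image of $o^-$, in the chart at $o^-$. Pull them back to a neighborhood of the cut spine in $Z$, and extend them to defining functions $x_0$ and $x_1$ on $Z$. Near $o^+$ these equal $x$ and $x\circ\tau_1^{-1}$. Using a cutoff, join them by defining functions $x_s$ with $x_s=x$ near $o^-$ and $x_s=x\circ\tau_s^{-1}$ near $o^+$.

For small $t$, the sets $C_s=\{x_s\ge t\}$ are convex manifolds. Let $a_1\in\partial C_s$ be the point above $o^-$. Then $\tau_s$ is an isometry between small balls in $C_s$ about $a_1$ and $a_2=\tau_sa_1$. It matches the vertical projections of the spine and of the germ of the ribbon, since it preserves the axis and the plane. For small $\mu$ and thin ribbons we thus obtain a smooth family of glued targets $W_s$ with ribbons. Under the two local isometries, the ribbons in $W_0$ and $W_1$ give the ribbons in $X_k$ and $X_{k+1}$.

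For $i=0,1$, solutions with $d<\mu$ in $W_i$ correspond bijectively to solutions with $d<\mu$ in $X_{k+i}$, with the same $n$. Indeed, cut a solution of either kind along a crossing arc of length less than $\mu$. The cut surface maps to $Z$, or to the cover of $X_{k+i}^+$, with boundary in $Z_i$. By the maximum principle it lies in $Z_i$, so it can be transferred to the other space. By the maximum principle again, it lies in the relevant convex manifold there. The same holds after twisting and perturbing the ribbons.

Apply Lemma \ref{gap} to $X_k$, $X_{k+1}$ and the family $W_s$. Replace the ribbons by $\iota_{m,\lambda}$, and take a generic small perturbation. By Lemma \ref{belt} this does not change $\Ncal(X_k)$ or $\Ncal(X_{k+1})$. All solutions with $n=0$ in $X_k$ and $X_{k+1}$ now have $d<\mu$. No solution with $n=0$ in any $W_s$ has $d=\mu$. By Propositions \ref{compact} and \ref{generic}, the solutions in the $W_s$ with $n=0$ and $d<\mu$ form a compact one-manifold. Its boundary consists of the solutions counted by $\Ncal(X_k)$ and $\Ncal(X_{k+1})$. So these two counts agree.

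\emph{Step 3: $\Ncal(X_r)=1$.} The surface $R_r$ is a disc in the boundary of the universal cover $\hat X_r$, and its spine is a star. Isotope it to a flat round disc in a coordinate chart, with the star radial, carrying the coordinates at its $2r$ ends along. Change $h$ on a compact set during the isotopy, so that it stays Euclidean in these coordinates and is finally Euclidean on the whole chart. Lemma \ref{collar} and the handle construction apply to this family. Then shrink the disc within the chart, until the half-space over a concentric ball of twice its radius is hyperbolic. None of this changes the count.

The $2r$ balls now have equal radii and are tangent to the disc from outside, with centers in its plane. A circle concentric with the disc is orthogonal to all of them. Each gluing map is the Euclidean reflection exchanging a pair of balls, followed by inversion in one of them. So it preserves this circle and the disc it bounds. The hyperbolic plane spanned by the circle therefore closes up to a complete totally geodesic surface $\Sigma_0\subset X_r^+$. This surface carries the fundamental group, so it is totally convex.

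After an isotopy, the ribbon lies in the totally geodesic hypersurface over the plane of the disc, and its boundary is $\Sigma_0\cap\partial X_r$. By the maximum principle every solution lies in $\Sigma_0$. It is then a holomorphic map of degree one onto $\Sigma_0\cap X_r$. So there is exactly one solution. It is nondegenerate, since its Jacobi operator is $\Delta-2$. The normal to $\Sigma_0$ inside the hypersurface extends the projected framing, so $n=0$. By Proposition \ref{compact} and the implicit function theorem, the same is true after small perturbations. Hence $\Ncal(X_r)=1$.

We conclude that $\Ncal(X,\iota)=1$, so every generic small perturbation of $\gamma$ bounds an immersed solution with $n=0$. \qed

\section{The Bound on the Euler Number}

\noindent\textit{Proof of Theorem \ref{A}:}

If \eqref{main} holds then $\delta\le\delta_e$, and Theorem \ref{B} provides the metric. Conversely, let $X$ be $E_e$ with a convex cocompact $\delta$-pinched metric, where $0<\delta\le1$. Put $\Gamma=\pi_1X$.

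The squared distance to a compact totally convex set is strictly convex outside that set. Smoothing it \cite{GW76} gives a compact convex manifold $D\subset X$ with $X\setminus D\cong Y\times\R$, where $Y=\partial D$. Comparing the two product structures on the end of $X$, we see that $Y$ is homotopy equivalent to the unit circle bundle of $E_e$, compatibly with the maps to $X$. By the Poincar\'e conjecture and Waldhausen's theorem \cite{Wal68}, $Y$ is a circle bundle over $S$ with Euler number $\pm e$, and its projection induces the map $\pi_1Y\to\Gamma$.

Fix a nonseparating simple closed curve $c\subset S$ and a section $\hat c\subset Y$ over $c$. Frame $\hat c$ by the fiber direction. Let $S_N$ consist of $N$ consecutive copies of $S\setminus c$ in the infinite cyclic cover dual to $c$. It has two boundary curves, and $\chi(S_N)=N\chi$. Put $F=\pi_1S_N\subset\Gamma$. Let $\hat D$ and $S_F$ be the covers of $D$ and $S$ associated with $F$. Then $S_N$ is a compact core of $S_F$, and $\partial\hat D$ is a circle bundle over $S_F$. Let $\gamma\subset\partial\hat D$ be the union of the two lifts of $\hat c$ over $\partial S_N$.

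\begin{lem}\label{top}
There is a compact convex manifold $C\subset\hat D$ that agrees with $\hat D$ near $\gamma$, and a ribbon $S_N\to\partial C$ with boundary $\gamma$, such that every band has a dual sphere. The ribbon framing differs from the fiber framing by $\pm Ne$ turns in total.
\end{lem}

\begin{proof}
The subgroup $F$ is quasiconvex in $\Gamma$, so it is convex cocompact \cite{Bow95}. Hence $\hat D$ has a proper smooth function $\psi$ that is strictly convex outside a compact set. Let $x$ be the distance to $\partial\hat D$. Define $C$ as the set where a regularized maximum of $-x$ and $\psi-\psi_0$ is at most $0$, for a large constant $\psi_0$. Then $C$ is a compact convex manifold with $\pi_1C=F$. Its boundary contains the part of $\partial\hat D$ over a neighborhood of $S_N$.

We now identify $\partial C$. Let $\Lambda_F\subset\Lambda_\Gamma$ be the limit sets in the sphere at infinity $S^3$ of the universal cover of $X$. Normal rays give homeomorphisms
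\[
Y\cong(S^3\setminus\Lambda_\Gamma)/\Gamma,\qquad \partial C\cong(S^3\setminus\Lambda_F)/F ,
\]
which are compatible on the common part of $\partial\hat D$ and $\partial C$. The bundle projection lifts to an equivariant map $S^3\setminus\Lambda_\Gamma\to\mathbb H^2$. There is also the equivariant homeomorphism $\Lambda_\Gamma\to\partial\mathbb H^2$. Together they define a continuous map $S^3\to\overline{\mathbb H^2}$. Indeed, $\Gamma$ acts cocompactly on $S^3\setminus\Lambda_\Gamma$, and if $g_i\in\Gamma$ converges to a point of $\partial\Gamma$, the $g_i$-translates of a compact set shrink to the corresponding limit point on both sides.

Let $\bar S_F$ be the compactification of $S_F$ by its two ideal boundary circles. We obtain a continuous map $\partial C\to\bar S_F$, which is a circle bundle over $S_F$ and has point fibers over $\partial\bar S_F$. Trivialize the bundle over $S_F$. This gives a continuous bijection, hence a homeomorphism, to $\partial C$ from the smooth manifold obtained from $\bar S_F\times S^1$ by collapsing the circles over $\partial\bar S_F$. The homeomorphism is a diffeomorphism near $S_N\times S^1$. By uniqueness of smoothings in dimension three \cite{Moi52,Mun60}, we may replace it by a diffeomorphism without changing it there.

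In this model any section over $S_N$ is a ribbon. Extend each cocore to a properly embedded arc in $\bar S_F$. The preimage of that arc is a dual sphere.

Choose the section to agree with the lift of $\hat c$ over one boundary curve. Over the other, it differs from the lift of $\hat c$ by $\pm Ne$ turns around the fiber. On both curves the ribbon framing is homotopic to the framing tangent to the torus that contains the curve. The second torus bounds a solid torus in $\partial C$ in which the fiber is a meridian. An ambient isotopy supported near this solid torus carries the second curve to the lift of $\hat c$. It carries the ribbon framing to the fiber framing with $\pm Ne$ turns added. The dual spheres are carried along.
\end{proof}

By Theorem \ref{C} there is an immersed minimal surface $u:S_N\to C$ whose boundary is as close to $\gamma$ as we please, and whose normal Euler number relative to the fiber framing is
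\[
n=\pm Ne .
\]
Below, implied constants do not depend on $N$. This is possible because the components of $\gamma$ are lifts of one fixed curve in the compact manifold $D$. By \eqref{GB},
\begin{equation}\label{area}
\delta\Area(u)+\tfrac12\int|A|^2\le2\pi N|\chi|+O(1).
\end{equation}

Let $U$ be the union of two disjoint tubular neighborhoods in $\hat D$ of the components of $\gamma$, lifted from one thin neighborhood of $\hat c$ in $D$. In a collar of $\partial\hat D$, the trace of $\nabla^2(-x)$ on every two-plane is bounded below by a positive constant. Take a convex nondecreasing function of $-x$ that is supported in this collar and has derivative at least $1$ on $U$. Integrating its Laplacian over the surface gives $\Area(u^{-1}U)=O(1)$. With \eqref{area} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{local}
\int_{u^{-1}U}(1+|A|)=O(\sqrt N).
\end{equation}

\begin{lem}\label{twistor}
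For either sign,
\[
2\pi(N\chi\pm n)\le\frac{2-5\delta}{3}\Area(u)+O(\sqrt N).
\]
\end{lem}

\begin{proof}
Reversing the orientation of $X$ changes the sign of $n$, so it is enough to treat one sign. Let $\mathcal Z$ be the twistor bundle of positive orthogonal complex structures, with fibers the unit two-sphere. Let $V$ be its vertical tangent bundle, with the connection induced by the Levi-Civita connection. The curvature form of $V$ is $\omega=\omega_v+\omega_h$. Here $\omega_v$ is the area form of the fibers, extended by zero on horizontal vectors, and $\omega_h$ is horizontal.

The complex structure that rotates $T$ and $\nu$ positively defines a lift $\hat u$ of $u$ to $\mathcal Z$. It satisfies $|d\hat u|=O(1+|A|)$ and $\hat u^*V=T\otimes_{\mathbb C}\nu$. So $\hat u^*\omega=(K+K^\perp)\,dA$, and the two parts of $\omega$ give the two parts of \eqref{GR} (compare \cite{FP09}):
\begin{equation}\label{split}
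\begin{aligned}
\hat u^*\omega_v&=\big(q-\tfrac12|A|^2\big)\,dA\le0,\\
\hat u^*\omega_h&=\big(\sec(T)+\Rm_{1234}\big)\,dA\le\tfrac{2-5\delta}{3}\,dA .
\end{aligned}
\end{equation}
The last inequality uses \eqref{berger}.

Along the boundary curve, let $\mathbf t$ be the unit tangent and $\mathbf n$ the inward normal to $\partial\hat D$. The map $I\mapsto I\mathbf t$ identifies the fiber of $\mathcal Z$ with the unit sphere in $\mathbf t^\perp$. It sends $\hat u$ to the inward conormal of the surface. So $\hat u$ lies in the open hemisphere centered at the point $I_0$ with $I_0\mathbf t=\mathbf n$. The framing is a unit tangent vector to the sphere at $I_0$.

Extend $I_0$ and this vector over $U$, and parallel transport the vector along meridians. This gives a unit section $\mathfrak s$ of $V$ over $U$, defined away from $-I_0$. On the open hemisphere, $\mathfrak s$ makes an acute angle with the projection of the framing. Hence along $\partial S_N$ the section $\hat u^*\mathfrak s$ is homotopic to the tensor product of $\mathbf t$ with the projected framing. If $\vartheta$ is the connection form of $\mathfrak s$, so that $d\vartheta=-\omega$, then
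\[
2\pi(N\chi+n)=\int_{S_N}\hat u^*\omega+\int_{\partial S_N}\hat u^*\vartheta .
\]

In polar coordinates $(\varrho,\phi)$ about $I_0$ on a fiber, $\vartheta=-(1-\cos\varrho)\,d\phi$. Let $\beta_1(\varrho)$ be nonincreasing, equal to $1$ for $\varrho\le\pi/2$ and to $0$ near $\pi$. Let $\beta_2$ be a cutoff function supported in $U$ and equal to $1$ near $\gamma$. By Stokes' theorem,
\[
2\pi(N\chi+n)=\int_{S_N}\hat u^*\omega',\qquad \omega'=\omega+d(\beta_1\beta_2\vartheta).
\]
On a fiber, $\omega'$ restricts to
\[
(1-\beta_1\beta_2)\,\omega_v-\beta_2\beta_1'\,(1-\cos\varrho)\,d\varrho\wedge d\phi,
\]
which is a nonnegative multiple of $\omega_v$. Thus $\omega'=f\omega_v+\omega_h+\omega''$, where $f\ge0$ and $\omega''$ is a bounded form, supported over $U$, that vanishes on pairs of vertical vectors. The pullback of $\omega''$ is $O(1+|A|)\,dA$. The lemma follows from \eqref{split} and \eqref{local}.
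\end{proof}

Since $|n|=N|e|$, Lemma \ref{twistor} says that
\begin{equation}\label{final}
2\pi N|e|\le2\pi N|\chi|+\frac{2-5\delta}{3}\Area(u)+O(\sqrt N).
\end{equation}
Suppose $\delta\le2/5$. Insert the area bound from \eqref{area}, divide by $2\pi N$, and let $N\to\infty$. We obtain
\[
|e|\le\Big(1+\frac{2-5\delta}{3\delta}\Big)|\chi|=\frac{2(1-\delta)}{3\delta}|\chi| ,
\]
which is \eqref{main}.

Suppose $\delta>2/5$. Project $u$ to $D$. Its two boundary curves are close to $\hat c$, with opposite orientations. Joining them by a thin annulus gives a cycle in the class $N[S]$. Integrating a fixed closed two-form on $D$ that has integral $1$ over $[S]$, we find $\Area(u)\ge c_0N-O(1)$ for some $c_0>0$. The coefficient of the area in \eqref{final} is now negative, so letting $N\to\infty$ gives $|e|<|\chi|$. \qed

\end{document}
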